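\documentclass[11pt]{amsart}
\usepackage{amssymb}
\title[The critical Sobolev exponent]{The critical Sobolev exponent for isomorphisms of free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\wn}[1]{[\![#1]\!]}
\begin{document}
\begin{abstract}
Let $2\leq n<m<\infty$. We prove that the free group factor generated by a semicircular system with $n$ elements is also generated by a semicircular system with $m$ elements lying in the Sobolev space $H^s$ of the number operator if and only if $s<\frac{n-1}{m-1}$. The obstruction is an estimate of free entropy. The converse is a quantitative form of the recent isomorphism theorem for free group factors, of which we give a complete proof. In particular, the optimal exponent for approximating the new generators by noncommutative polynomials in the old ones is $\frac{n-1}{2(m-1)}$.
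\end{abstract}
\maketitle

\section{Introduction}
D. Voiculescu (\cite{Vo2}) showed that $m$ free self-adjoint variables with finite free entropy cannot be generated by noncommutative power series in $n<m$ variables from the same von Neumann algebra. M. B. \c Stefan (\cite{St}) removed the freeness assumption by means of the following estimate: if the generators $y_1,\ldots,y_m$ of a II$_1$-factor are within $\|\cdot\|_2$-distance $\omega$ of polynomials of degree $d$ in $n<m$ other generators, then
\begin{equation}\label{stefan}
\chi(y_1,\ldots,y_m)\leq C+(m-n)\log\omega+n\log d .
\end{equation}
The same method gave lower bounds, growing with $n$, for the hyperfinite and abelian dimensions of $\mc{L}(\mb{F}_n)$ defined by L. Ge and S. Popa (\cite{GP}). Behind both results lies the question of how much $\mc{L}(\mb{F}_n)$ remembers of $n$. As a von Neumann algebra it remembers nothing: the free group factors were shown to be isomorphic in a recent preprint of OpenAI (\cite{OA}), and D. Shlyakhtenko (\cite{Sh}) adapted the proof to the $C^*$-algebras generated by semicircular systems. So the number of generators is preserved by analytic changes of variables, and is lost under continuous ones.

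We find the exact regularity at which it becomes possible to pass from $n$ to $m>n$ generators. Let $\mc{S}_n\cong\mc{L}(\mb{F}_n)$ be generated by a semicircular system $x_1,\ldots,x_n$. Let $\Delta$ be the number operator on $L^2(\mc{S}_n)$, which equals $d$ on the polynomials of degree $\leq d$ orthogonal to all polynomials of smaller degree, and let $H^s=H^s(\mc{S}_n)$ be the domain of $\Delta^{s/2}$. Our main result (Theorem \ref{main}) states that, for $2\leq n<m<\infty$,
$$\begin{array}{c}\mc{S}_n\mbox{ is generated by a semicircular}\\ \mbox{system }y_1,\ldots,y_m\in H^s\end{array}\quad\Longleftrightarrow\quad s<\frac{n-1}{m-1}.$$
Moreover, given $s'<1$, one can arrange that $x_1,\ldots,x_n$ belong to the space $H^{s'}$ of the new system. It follows that the supremum of the exponents $\alpha$ for which the $y_i$ can be approximated by polynomials of degree $d$ with error $O(d^{-\alpha})$ is $\frac{n-1}{2(m-1)}$ (Corollary \ref{rate}). For $n=2$, $m=3$ this is $\frac14$. The estimate (\ref{stefan}) gives only $\alpha\leq 2$ in that case, and we know of no earlier isomorphism with any $\alpha>0$.

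The mechanism of the construction comes from \cite{OA}: a trace preserving flow, defined by a cocycle of a free group, moves the generators very little while it multiplies a long word by a prescribed unitary, and a Nielsen move then absorbs an additional generator. Reaching the critical exponent requires an absorption step which can be iterated with almost no loss. We obtain it from three further ingredients. The additional generators are taken to be Haar partial isometries, which unlike Haar unitaries have smooth logarithms. We steer $r$ words with $r+1$ variables, so that the linearized problem has a spectral gap. Finally, we bound the Jacobian of the flow independently of the length of the words. No result of \cite{OA} or \cite{Sh} is assumed. In the obstruction, the gain of $1$ in $n-1$ and $m-1$ comes from counting microstates up to unitary conjugation, an idea of K. Jung and B. Hayes (\cite{Ju}, \cite{Hay}).

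Section \ref{ent} contains the estimate of free entropy. In Section \ref{abs} we construct the isomorphisms when the number of generators is large (Theorem \ref{large}), and in Section \ref{amp} we reach all $n\geq2$ by compression.

We recall now the facts from free probability which will be needed (\cite{VDN}). All algebras are tracial, with trace $\tau$, and all morphisms preserve the trace. Semicircular elements have variance $1$, and $P_k$ are the orthonormal (Chebyshev) polynomials of the semicircle law. The space $L^2(\mc{S}_n)$ is the full Fock space over $\mb{C}^n$, and $\Delta$ is the length of tensors. For tuples, $\|y\|_2^2=\sum_i\|y_i\|_2^2$. The free entropy of $y=(y_1,\ldots,y_m)$ in the presence of $x$ is (\cite{Vo3})
$$\chi(y:x)=\sup_R\inf_{p,\epsilon}\limsup_{k\to\infty}\left(\frac1{k^2}\log\mathrm{vol}\,\Gamma_R(y:x;p,k,\epsilon)+\frac m2\log k\right).$$
Here $\Gamma_R(y:x;p,k,\epsilon)$ consists of the $Y\in(M_k^{sa})^m$ for which there is a tuple $X$ such that $(Y,X)$ has norms $\leq R$ and has the moments of $(y,x)$ of order $\leq p$ up to $\epsilon$. Volume refers to the norm $\sqrt k\|\cdot\|_2$. If $x\subset W^*(y)$, then $\chi(y:x)=\chi(y)$, which is finite for a semicircular system.

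If $a_i$ are free and centered, then (\cite{Vo4})
\begin{equation}\label{khin}
\Big\|\sum a_i\Big\|\leq 3\Big(\sum\|a_i\|^2\Big)^{1/2}.
\end{equation}
If $|g|$ is the word length in a free group and $z_g$ are operators, then
\begin{equation}\label{haag}
\Big\|\sum_{|g|\leq d}\lambda(g)\otimes z_g\Big\|\leq\Big\|\sum_{|g|\leq d}\|z_g\|\lambda(g)\Big\|\leq (d+1)^{3/2}\Big(\sum\|z_g\|^2\Big)^{1/2}
\end{equation}
by Haagerup's inequality (\cite{Ha}), whatever the rank. If $W$ is a Haar unitary free from a projection $p$, then $Wp$ has spectral radius $\tau(p)^{1/2}$ (\cite{HL}). Finally (\cite{Vo1}), $M_r*\mc{S}_n=M_r\otimes\mc{S}_{r^2n}$: the real and imaginary parts of the entries of the $n$ semicircular elements form, after normalization, a semicircular system.

\section{Polynomial approximation and free entropy}\label{ent}
In this section we show that $m>n$ elements of $H^{\frac{n-1}{m-1}}(\mc{S}_n)$ have free entropy $-\infty$ in the presence of $x=(x_1,\ldots,x_n)$. We begin with the elementary relation between Sobolev regularity and approximation. Let $E_d(y)=\|1_{(d,\infty)}(\Delta)y\|_2$ be the distance from $y$ to the polynomials of degree $\leq d$.

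\begin{lem}\label{crit}
If $y\in H^s$, then $E_d(y)=O(d^{-s/2})$. If $E_d(y)=O(d^{-\alpha})$, then $y\in H^s$ for all $s<2\alpha$. If $a,b>0$ and there are $y_\nu\in H^1$ with $\|y-y_\nu\|_2=O(e^{-a\nu})$ and $\|\Delta^{1/2}y_\nu\|_2=O(e^{b\nu})$, then $y\in H^s$ for all $s<\frac a{a+b}$.
\end{lem}
\begin{proof}
The first assertion is Markov's inequality, and the second follows by summing over dyadic intervals of the spectrum. For the third, $E_d(y)\leq\|y-y_\nu\|_2+d^{-1/2}\|\Delta^{1/2}y_\nu\|_2$. Taking $\nu=[\frac{\log d}{2(a+b)}]$ gives $E_d(y)=O(d^{-\frac{a}{2(a+b)}})$.
\end{proof}

The next estimate takes the place of (\ref{stefan}). It measures the $y_i$ by their sensitivity to semicircular noise.

\begin{prop}\label{estimate}
Let $n\geq2$ and let $y_1,\ldots,y_m\in\mc{S}_n$ be self-adjoint. If $t,\omega\in(0,1]$ and $\sum_i\langle(1-e^{-t\Delta})y_i,y_i\rangle\leq\omega^2$, then
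\begin{equation}\label{est}
\chi(y:x)\leq C+(m-1)\log\omega+\frac{n-1}{2}\log\frac1t ,
\end{equation}
where $C$ depends only on $m$, $n$ and $a=\|y\|_2+1$.
\end{prop}
\begin{proof}
Let $s_2,\ldots,s_n$ be a semicircular system free from $x$. Put $x_1'=x_1$ and $x_j'=e^{-t}x_j+\sqrt{1-e^{-2t}}s_j$ for $j\geq2$, and let $y'$ be the image of $y$ under the embedding $x\mapsto x'$. Then $\langle y_i',y_i\rangle=\langle e^{-t\Delta'}y_i,y_i\rangle$, where $\Delta'$ counts the letters $2,\ldots,n$ in a tensor. Hence $\|y'-y\|_2\leq\sqrt2\omega$. Choose an $m$-tuple $P$ of self-adjoint polynomials with $\|y-P(x)\|_2<\omega$. It satisfies $\|P(x')-P(x)\|_2<4\omega$.

Fix $R\geq2$ and real diagonal matrices $\Lambda_k\in M_k$ of norm $\leq2$ which converge in distribution to $x_1$. Let $p,k$ be large and $\epsilon$ small, and let $Y\in\Gamma_R(y:x;p,k,\epsilon)$, with a corresponding tuple $X$. Ordering the eigenvalues of $X_1$ gives a unitary $U_Y$ for which $\|U_YX_1U_Y^*-\Lambda_k\|_2$ is as small as we wish. Thus $X^0=(\Lambda_k,U_YX_2U_Y^*,\ldots,U_YX_nU_Y^*)$ is an arbitrarily good microstate of $x$, and $\|U_YYU_Y^*-P(X^0)\|_2<\omega$. Consider
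$$\Omega_Y=\{Z\in(M_k^{sa})^{n-1}\mid \|Z\|_2^2\leq n,\ \|P(\Lambda_k,Z)-U_YYU_Y^*\|_2<5\omega\}.$$
Let $S_2,\ldots,S_n$ be independent normalized GUE matrices. They are asymptotically free, in probability, from every bounded sequence of constant tuples (\cite{Vo4}). So, with $p,k,\epsilon$ chosen independently of $Y$, the random tuple $Z_j=e^{-t}X^0_j+\sqrt{1-e^{-2t}}S_j$ belongs to $\Omega_Y$ with probability $\geq\frac12$. Its density is at most $(k/\pi t)^{(n-1)k^2/2}$, whence
$$\mathrm{vol}\,\Omega_Y\geq\tfrac12(\pi t/k)^{(n-1)k^2/2}.$$
The ball $\|Z\|_2^2\leq n$ has volume at most $(C/k)^{(n-1)k^2/2}$. A maximal set $\mc{Y}$ of microstates with pairwise disjoint sets $\Omega_Y$ therefore has at most $2(C/t)^{(n-1)k^2/2}$ elements. By maximality, every microstate $Y$ is within $10\omega$ of a unitary conjugate of an element of $\mc{Y}$.

The unitary group has an $\omega$-net for the operator norm with at most $(C/\omega)^{k^2}$ elements (\cite{Sz}). So $\Gamma_R(y:x;p,k,\epsilon)$ is covered by $|\mc{Y}|(C/\omega)^{k^2}$ balls of $\|\cdot\|_2$-radius $(10+2a)\omega$. Each has volume at most $(C\omega^2/k)^{mk^2/2}$. The constants do not depend on $R$, and (\ref{est}) follows.
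\end{proof}

\begin{thm}\label{obstruction}
Let $2\leq n<m$ and $s=\frac{n-1}{m-1}$. If $y_1,\ldots,y_m\in\mc{S}_n\cap H^s$ are self-adjoint, then $\chi(y:x)=-\infty$.
\end{thm}
\begin{proof}
Since $s<1$, the quotient $(1-e^{-td})/t^s$ is at most $d^s$ and tends to $0$ with $t$. By dominated convergence, Proposition \ref{estimate} applies with $\omega=o(t^{s/2})$ as $t\to0$. The right side of (\ref{est}) equals $C+(m-1)\log(\omega t^{-s/2})$, which tends to $-\infty$.
\end{proof}

For semicircular variables, the power series of \cite{Vo2} and \cite{St} can thus be replaced by a much larger class.

\begin{cor}
If $y_1,\ldots,y_m$ generate $\mc{S}_n$, have finite free entropy and belong to $H^s$ for every $s<1$, then $m\leq n$.
\end{cor}

\section{Absorption of free partial isometries}\label{abs}
In this section we construct isomorphisms $\mc{S}_{N'}\to\mc{S}_N$ for large $N$, with Sobolev exponent close to $N/N'$. We first exchange the additional semicircular generators for partial isometries. Then we build automorphisms which make an element less sensitive to these partial isometries, at the price of making it more sensitive, by almost the same factor, to almost the same number of the remaining variables.

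Fix $r\geq2$ and a diagonal projection $p\in M_r$ of rank $r-1$. Throughout the section, $C$ denotes constants which depend only on $r$. Let $X_1,\ldots,X_{n_0}$ be semicircular and $W_1,\ldots,W_{m_0}$ be Haar unitaries, all free from each other and from $M_r$. Put $v_a=W_ap$ and
$$\mc{N}=W^*(M_r,X_1,\ldots,X_{n_0})=M_r\otimes\mc{S}_{r^2n_0},\qquad\mc{M}=W^*(\mc{N},v_1,\ldots,v_{m_0}).$$
Let $E:\mc{M}\to\mc{N}$ be the conditional expectation. Define derivations by $\partial_jX_j=1\otimes1$ and $\delta_aW_a=1\otimes W_a$, each vanishing on $M_r$ and on all the other generators. The letter $D$ stands for any of them. Tensors form a bimodule by $x(a\otimes b)y=xa\otimes by$, and we write $(a\otimes b)\#\xi=a\xi b$. Between tensors, $\#$ is the product of $\mc{M}\bar\otimes\mc{M}^{op}$.

The alternating products of the $P_k(X_j)$, $k\geq1$, of the nonzero powers of the $W_a$ and of an orthonormal basis of $M_r\ominus\mb{C}$ form an orthonormal basis of the free product. Since $\partial P_k=\sum_{i<k}P_i\otimes P_{k-1-i}$, each $D$ maps different basis words to orthogonal vectors. For a basis word $f$, the number $\|\partial_jf\|_2^2$ is its degree in $X_j$, and $\|\delta_af\|_2^2$ is its number of letters $W_a^{\pm1}$. In particular the derivations are closable.

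\begin{defn}
Let $\mc{P}$ be the $*$-algebra generated by $M_r$, the $X_j$ and the $v_a$, and let $\mc{H}\subset L^2(\mc{M})$ be its closure for the norm $\|f\|_2+\sum_D\|Df\|_2$. The \emph{Lipschitz algebra} $\mc{L}$ consists of the $f\in\mc{H}$ for which $\|f\|+\sum_D\|Df\|$ is finite. An automorphism $\alpha$ of $\mc{M}$ is \emph{admissible} if it fixes $M_r$, if $\alpha(X_j)\in\mc{L}$, and if $\alpha(v_a)=U_ap$, where $U_a$ is a unitary in $\mc{L}$ or in $\mc{L}W_a$.
\end{defn}

The description of the basis gives $E\mc{H}\subset\mc{H}$ and, for $f\in\mc{H}$,
\begin{equation}\label{poinc}
\begin{gathered}
\|f-Ef\|_2\leq\sum_a\|\delta_af\|_2,\qquad\|\partial_jEf\|_2\leq\|\partial_jf\|_2,\\
\|(1\otimes\Delta)^{1/2}Ef\|_2^2=\sum_j\|\partial_jEf\|_2^2 .
\end{gathered}
\end{equation}
By approximating one factor at a time, one sees that the Leibniz rule holds in $\mc{L}$ and that $\mc{L}$ is a Banach $*$-algebra. For $f=f^*\in\mc{L}$ and a polynomial $\phi$, the tensor $D\phi(f)$ is the product of the divided difference of $\phi$ at $(f\otimes1,1\otimes f)$ with $Df$. Hence $\mc{L}$ is stable under $C^1$ functional calculus, and $\|D\phi(f)\|\leq\|\phi'\|_\infty\|Df\|$.

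\begin{lem}\label{chain}
An admissible automorphism $\alpha$ preserves $\mc{H}$ and $\mc{L}$. Writing $\alpha$ also for $\alpha\otimes\alpha$, one has
\begin{equation}\label{ch}
D\alpha(f)=\sum_j\alpha(\partial_jf)\#D\alpha(X_j)+\sum_a\alpha(\delta_af)\#\big((DU_a)U_a^*\big).
\end{equation}
\end{lem}
\begin{proof}
Both sides satisfy the same Leibniz rule and agree on $M_r$, $X_j$, $v_a$ and $v_a^*$, hence on $\mc{P}$. The second factors on the right are bounded, so the formula extends to $\mc{H}$.
\end{proof}

\begin{lem}\label{isom}
{\rm(a)} There is a skew-adjoint $A_a\in\mc{L}\cap W^*(p,v_a)$ such that $e^{A_a}p=v_a$, $E(A_a)=0$, $\|A_a\|+\|\delta_aA_a\|\leq C$, and $DA_a=0$ for $D\neq\delta_a$.

{\rm(b)} If $n_0\geq1$, then $\mc{M}=M_r\otimes W^*(y)$ for a semicircular system $y\subset\mc{L}$ with $r^2n_0+(r^2-1)m_0$ elements. Moreover $\mc{H}$ is continuously included in $M_r\otimes H^1(W^*(y))$.
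\end{lem}
\begin{proof}
(a) Write $v=v_a$. Its spectral radius is less than $1$, so $T=(1+v)p=p+v$ is bounded below on the range of $p$. Put $T^+=(T^*T+1-p)^{-1}T^*$ and $Y=v-p$. Then $T^+T=p$, and $T^*Y=pv-v^*p$ is skew-adjoint. Therefore
$$K=YT^+-(YT^+)^*-(T^+)^*T^*YT^+$$
is skew-adjoint and $KT=Y$, that is, $(1+K)p=(1-K)v$. The element $A_a=2i\arctan(-iK)$ satisfies $e^{A_a}=(1-K)^{-1}(1+K)$, so $e^{A_a}p=v$. The assertions about its derivatives are clear from the formula.

Let $e\in\{p,1-p\}$. The number $\tau(eA_a)$ is purely imaginary. It is also real, because $A_a$ is a norm limit of real polynomials in $p,v,v^*$, whose moments are real. So it vanishes. Since $W^*(p,W_a)$ and $\mc{N}$ are free over $W^*(p)$, this means that $E(A_a)=0$.

(b) We adjoin the $v_a$ one at a time, starting from $\mc{N}$. Suppose that the algebra obtained so far is $M_r\otimes W^*(y)$. Assemble $(r-1)^2$ elements of $y$ into a semicircular $(r-1)\times(r-1)$ matrix $z=pzp$, and let $y'$ be the rest of $y$.

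Let $c_0$ be an $r\times(r-1)$ matrix of free circular elements, free from $y'$. Like $z$, the matrix $|c_0|$ is free from $M_{r-1}$. The law of $c_0^*c_0$ is free Poisson of parameter $\frac r{r-1}>1$. Thus $|c_0|$ has a density $g(t)\sqrt{(t-t_0)(t_1-t)}$ on an interval $[t_0,t_1]\subset(0,\infty)$, with $g$ smooth and positive. The increasing map $\psi:[-2,2]\to[t_0,t_1]$ which carries the semicircle law to this law is consequently a $C^1$ diffeomorphism.

Put $c=v_a\psi(z)$. Jointly with $M_r$ and $y'$, it has the distribution of $W|c_0|$, where $W$ is a Haar unitary free from everything else. The polar part of $c_0$ can be absorbed in $W$, and $W$ can be absorbed in a circular matrix. So this is also the distribution of $Wc_0$, and of $c_0$. Hence $y'$ and the normalized real and imaginary parts of the entries of $c$ form a semicircular system. It has $2r(r-1)-(r-1)^2=r^2-1$ more elements than $y$. Conversely, $z=\psi^{-1}(|c|)$ and $v_a=c|c|^{-1}$.

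In the end, the final system $y$ and the family $(X_j,v_a)$ are obtained from each other and from $M_r$ by algebraic operations and $C^1$ functional calculus. So $y\subset\mc{L}$. Let $D'$ be the difference quotient with respect to an element of $y$, applied entrywise; its values lie in a bimodule which embeds in $\mc{M}\bar\otimes\mc{M}^{op}$. For the same reason, $D'X_j$ and $D'e^{A_a}$ are bounded. Formula (\ref{ch}) holds on $\mc{P}$ for $D'$, with $\alpha=\mathrm{id}$ and $U_a=e^{A_a}$, and gives the last assertion.
\end{proof}

Choose now a set $I$ of $r+1$ indices $j$, a set $I_0$ of two further indices $j$, and a set $J$ of $r$ indices $a$. Call $f\in\mc{L}$ \emph{local} if $\partial_jf=0$ for $j\notin I\cup I_0$ and $\delta_af=0$ for $a\notin J$. For $f\in\mc{L}$ and an integer $L\geq3$, put
$$|f|_I=\sum_{j\in I}\|\partial_jf\|,\qquad|f|_J=\sum_{a\in J}\|\delta_af\|,\qquad|f|_0=\sum_{j\in I_0}\|\partial_jf\|_2,$$
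$$\wn{f}=|f|_I+\sqrt L\,|f|_J+(\log L)^{-1/2}|f|_0 .$$
Note that $|f|_0$ involves only the $2$-norm, and that $\wn{fg}\leq\wn{f}\|g\|+\|f\|\wn{g}$. The essential point in the next proposition is that $C$ does not depend on $L$.

\begin{prop}\label{step}
There are local unitaries $w_a\in\mc{L}\cap\mc{N}$ and $U_a\in\mc{L}$, for $a\in J$, and an automorphism $\Phi$ of $\mc{M}$ which fixes $M_r$, all the $v_a$, and the $X_j$ with $j\notin I$, such that:
\begin{enumerate}
\item[(i)] for $j\in I$, the elements $\Phi^{\pm1}(X_j)\in\mc{L}$ are local, $\wn{\Phi^{\pm1}(X_j)}\leq C$ and $\|\Phi^{\pm1}(X_j)-X_j\|\leq CL^{-1/2}$;
\item[(ii)] $\Phi(w_a)^*v_a=U_ap$, $\wn{w_a}\leq C\sqrt L$ and $\wn{U_a-w_a^*}\leq1$;
\item[(iii)] $\|\Phi(f)-f\|_2\leq CL^{-1/2}\sum_{j\in I}\|\partial_jf\|_2$ for $f\in E\mc{H}$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: the words.} Let $F$ be the distribution function of the semicircle law, and put $u_j=\exp(2\pi iF(X_j))$ for $j\in I\cup I_0$. This is a Haar unitary which generates $W^*(X_j)$, and $\|\partial_ju_j\|\leq C$. The $u_j$ generate a free group $\Gamma$, and $\mc{M}=W^*(\Gamma)*\mc{Q}$, where $\mc{Q}$ is generated by $M_r$, the $v_a$ and the other $X_j$.

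Let $b,b'$ be the two $u_j$ with $j\in I_0$. As $\gamma$ runs over the $2^\ell$ positive words of length $\ell$ in $b,b'$, the elements $\gamma b\gamma$ freely generate a subgroup, because their middle letters never cancel. So we can choose free elements $b_{ajk}$ ($a\in J$, $j\in I$, $1\leq k\leq L$) of length at most $C\log L$ in $b,b'$. Define
$$w_a=\prod_{j\in I}\prod_{k=1}^L b_{ajk}u_j ,$$
and let $g_{ajk}$ be the initial segment of this product which ends with $b_{ajk}$. The $b_{ajk}$ and the $u_j$, $j\in I$, are a basis of a free subgroup $\Gamma_L$. The passage from the $b_{ajk}$ to the $g_{ajk}$ is triangular, so the $g_{ajk}$ and the $u_j$ are another basis. Let $|g|$ be the word length on $\Gamma_L$ in this second basis. For $h\in(\mb{R}\Gamma_L)^J$, put
$$[h]=\sum_{d\geq0}(d+1)^2\|h\,1_{\{|g|=d\}}\|_2 .$$

\emph{Step 2: a linear system.} Fix a real Laurent polynomial $\phi(z)=(1-z)\kappa(z)$ such that $0\leq\phi\leq1$ on the circle and $(r+\frac12)\|\phi\|_2^2>r$. One can take $\phi=1-|\frac1q\sum_{0\leq i<q}z^i|^2$ with $q$ large. Consider the $J\times I$ matrix
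$$G_{aj}=\sum_kg_{ajk}\,\phi(u_j).$$
We claim that $c_0L\leq GG^*\leq c_1L$, with $0<c_0<c_1$ depending only on $r$.

For a basis element $g$, let $\Pi_g$ project $\ell^2(\Gamma_L)$ onto the reduced words which begin with $g$. For $\xi\in\ell^2(\Gamma_L)^J$, write $G^*\xi=\eta+\eta'$, where, with $g=g_{ajk}$,
$$\eta_j=\phi(u_j)\sum_{a,k}g^{-1}(1-\Pi_g)\xi_a,\qquad\eta'_j=\phi(u_j)\sum_{a,k}g^{-1}\Pi_g\xi_a .$$
The vector $u_j^ig^{-1}(1-\Pi_g)\xi_a$ is supported on words which begin with $u_j^ig^{-1}$, and these supports are disjoint. Hence $\|\eta\|^2=\|\phi\|_2^2\sum_{a,j,k}\|(1-\Pi_g)\xi_a\|^2$. Since the $\Pi_g$ are mutually orthogonal,
$$\|\phi\|_2^2\big((r+1)L-1\big)\|\xi\|^2\leq\|\eta\|^2\leq(r+1)L\|\xi\|^2 .$$
By Cauchy--Schwarz, $\|\eta'\|^2\leq rL\sum_{a,j,k}\|\Pi_g\xi_a\|^2\leq rL\|\xi\|^2$. The claim follows from the choice of $\phi$.

Let $B=1-GG^*/(c_1L)$, so that $\|B\|\leq1-c_0/c_1$. For an integer $\nu$, to be chosen at the end, let $h_j$ be $\kappa(u_j)$ times the $j$-th row of $(c_1L)^{-1}G^*\sum_{0\leq i<\nu}B^i$. Let $\rho_a$ be the $a$-th row of $B^\nu$ and $1_a$ the $a$-th row of the identity matrix. Then
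\begin{equation}\label{system}
\sum_{j,k}g_{ajk}(1-u_j)h_j=1_a-\rho_a .
\end{equation}
The entries of $B^i$ are supported in the ball of radius $Ci$, and their $2$-norms decay exponentially in $i$. Therefore
\begin{equation}\label{hsmall}
[h_j]\leq CL^{-1/2}\ \mbox{ for every }\nu,\qquad[\rho_a]\to0\ \mbox{ as }\nu\to\infty .
\end{equation}

\emph{Step 3: the flow.} For $h\in(\mb{R}\Gamma)^J$ define the skew-adjoint element
$$\Sigma(h)=\sum_{a,g}h(a,g)\,gA_ag^{-1}.$$
On the algebraic free product of $\mb{C}\Gamma$ and $\mc{Q}$, let $\Xi$ be the derivation which vanishes on $\mc{Q}$, $b$, $b'$ and satisfies
$$\Xi(u_j)=[\Sigma(h_j),u_j]=\Sigma\big((1-u_j)h_j\big)u_j\qquad(j\in I).$$
Then $\Xi(g)=\Sigma(c(g))g$ for a cocycle $c:\Gamma\to(\mb{R}\Gamma)^J$, and (\ref{system}) says that
\begin{equation}\label{wflow}
\Xi(w_a)=\big(A_a-\Sigma(\rho_a)\big)w_a .
\end{equation}

We check that $\tau\circ\Xi=0$. This functional vanishes on commutators and on $\mc{Q}$. So it suffices to consider $f=g_1$ and $f=g_1q_1\cdots g_kq_k$, with $g_i\in\Gamma\setminus\{e\}$ and $q_i\in\mc{Q}$ centered. Then $\tau(\Xi f)$ is a linear combination of terms $\tau(gA_ag^{-1}f')$, where $f'$ is a cyclic permutation of $f$ beginning with some $g_i$. The word $gA_ag^{-1}$ is reduced, contains a letter from $\mc{Q}$, and has odd length. The reduced word $f'^*$ either has no letter from $\mc{Q}$ or has even length. So the two are orthogonal, and each term vanishes.

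Now solve, in the Banach algebra of local elements of $\mc{L}$, the polynomial differential equation
$$V_j'(t)=\Sigma_t(h_j)V_j(t),\qquad V_j(0)=1\qquad(j\in I),$$
where $\Sigma_t$ is obtained from $\Sigma$ by substituting $V_j(t)u_j^{\pm1}V_j(t)^*$ for $u_j^{\pm1}$. The $V_j(t)$ are unitary, because $\Sigma_t(h_j)$ is skew-adjoint. Their norms in $\mc{L}$ therefore satisfy a linear differential inequality. So the solution exists for all real $t$, and it is real analytic.

The substitution defines a $*$-homomorphism $\Phi_t$ from the algebraic free product to $\mc{M}$, with $\frac d{dt}\Phi_t=\Phi_t\circ\Xi$. The analytic function $\tau(\Phi_tf)$ has derivatives $\tau(\Xi^kf)=0$ at $t=0$, so it is constant. Thus $\Phi_t$ extends to an endomorphism of $\mc{M}$. Both $\Phi_{t'}\Phi_t(u_j)$ and $\Phi_{t'+t}(u_j)$ solve the same initial value problem in $t$, so the $\Phi_t$ form a group of automorphisms. They are admissible, since $\Phi_t(X_j)=V_j(t)X_jV_j(t)^*$, and
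\begin{equation}\label{xflow}
\frac d{dt}\Phi_t(X_j)=\Phi_t\big([\Sigma(h_j),X_j]\big)\qquad(j\in I).
\end{equation}
We put $\Phi=\Phi_1$.

\emph{Step 4: the velocity.} We claim that, for $h\in(\mb{R}\Gamma_L)^J$,
\begin{equation}\label{vel}
\|\Sigma(h)\|\leq C\|h\|_2,\qquad\wn{\Sigma(h)}\leq C\sqrt L\,[h].
\end{equation}
The first inequality follows from (\ref{khin}), because the algebras $g\mc{Q}g^{-1}$ are free. For the second we may assume that $h$ is supported on $\{|g|=d\}$. We have $\delta_a\Sigma(h)=(\sum_gh(a,g)g\otimes g^{-1})\#\delta_aA_a$, so $|\Sigma(h)|_J\leq C[h]$ by (\ref{haag}).

On words in $\Gamma$ and the $A_a$ we have $\partial_jf=d_jf\#((\partial_ju_j)u_j^*)$, where $d_j$ is the derivation with $d_ju_j=1\otimes u_j$ which vanishes on the other letters. It is therefore enough to estimate $d_j$. For $g\in\Gamma$,
$$d_jg=\sum_{k\in\Gamma}\varepsilon_g(k)\,k\otimes k^{-1}g ,$$
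where $\varepsilon_g$ is the Fox derivative of $g$ with respect to $u_j$. It satisfies $\varepsilon_{gg'}=\varepsilon_g+g\varepsilon_{g'}$, and $\|\varepsilon_g\|_2^2$ is the number of letters $u_j^{\pm1}$ in the reduced word of $g$ in $\Gamma$. Consequently
$$d_j\Sigma(h)=\sum_k\big(k\otimes k^{-1}z_k-z_kk\otimes k^{-1}\big),\qquad z_k=\sum_{a,g}\varepsilon_g(k)h(a,g)\,gA_ag^{-1},$$
and the first inequality in (\ref{vel}) gives
$$\sum_k\|z_k\|^2\leq C\|h\|_2^2\max_{|g|=d}\|\varepsilon_g\|_2^2 .$$

If $j\in I_0$, the maximum is at most $CdL\log L$. The elements $k$ are orthonormal, so $\|d_j\Sigma(h)\|_2\leq C\sqrt{L\log L}\,[h]$.

If $j\in I$, the maximum is at most $dL$. In this case the Fox derivative of an element $g_{aj'k'}$ is a sum of basis elements $g_{ajk}$. Hence $\varepsilon_g$ is supported in the ball of radius $d+1$ of $\Gamma_L$. Applying (\ref{haag}) to each of the two sums, we get $\|d_j\Sigma(h)\|\leq C(d+2)^{3/2}\sqrt{dL}\|h\|_2\leq C\sqrt L\,[h]$. This proves (\ref{vel}).

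Similarly, $d_jw_a=\sum_kg_{ajk}\otimes g_{ajk}^{-1}w_a$ for $j\in I$, and $w_a$ has at most $CL\log L$ letters. So $\wn{w_a}\leq C\sqrt L$.

\emph{Step 5: conclusion.} By (\ref{hsmall}) and (\ref{vel}), the commutator in (\ref{xflow}) has norm at most $CL^{-1/2}$, and its seminorm $\wn{\cdot}$ is at most $C$. Let $\mu(t)=1+\max_{j\in I}\wn{\Phi_t(X_j)}$. Lemma \ref{chain} gives $\wn{\Phi_t(f)}\leq\mu(t)\wn{f}$ for $f\in\mc{L}$. Integrating (\ref{xflow}) and using Gr\"onwall's inequality, we obtain $\mu(t)\leq C$ for $|t|\leq1$, independently of $L$ and $\nu$. This proves (i).

Put $U_a(t)=\Phi_t(w_a)^*e^{tA_a}$ and $U_a=U_a(1)$. Then $U_ap=\Phi(w_a)^*v_a$ and $U_a(0)=w_a^*$. By (\ref{wflow}),
$$U_a'(t)=\Phi_t\big(w_a^*\Sigma(\rho_a)\big)e^{tA_a}.$$
Hence $\wn{U_a-w_a^*}\leq C\sqrt L\,[\rho_a]$, which is at most $1$ if $\nu$ is large. This proves (ii).

It suffices to prove (iii) for polynomials $f$ in $M_r$ and the $X_j$. We have $[\Sigma(h_j),X_j]=\sum_a\zeta_{ja}\#A_a$, where
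$$\zeta_{ja}=(1\otimes X_j-X_j\otimes1)\#\sum_gh_j(a,g)\,g\otimes g^{-1}\in\mc{N}\otimes\mc{N}^{op}$$
has norm at most $CL^{-1/2}$, by (\ref{haag}). Thus $\frac d{dt}\Phi_t(f)=\Phi_t\big(\sum_{j,a}(\partial_jf\#\zeta_{ja})\#A_a\big)$. The element $A_a$ is centered and free from $\mc{N}$ over $W^*(p)$, so for $y,z\in\mc{N}$
$$\tau(A_a^*yA_az)=\sum_{e,e'\in\{p,1-p\}}\frac{\tau(ye)\tau(ze')}{\tau(e)\tau(e')}\|eA_ae'\|_2^2 .$$
It follows that $\|\zeta\#A_a\|_2\leq r\|A_a\|_2\|\zeta\|_2$ for $\zeta\in\mc{N}\otimes\mc{N}^{op}$, and this gives (iii).
\end{proof}

\subsection{Isomorphisms for large numbers of generators}
\begin{defn}
An isomorphism $\theta:\mc{S}_m\to\mc{S}_n$ is \emph{$(s,s')$-regular} if it maps the semicircular generators of $\mc{S}_m$ into $H^s(\mc{S}_n)$, and $\theta^{-1}$ maps those of $\mc{S}_n$ into $H^{s'}(\mc{S}_m)$.
\end{defn}

\begin{thm}\label{large}
Let $k,l\geq1$, $N\geq r^2(k(r+1)+2)$ and $N'=N+lr(r^2-1)$. For all $s<\frac k{k+l}$ and $s'<1$ there is an $(s,s')$-regular isomorphism $\mc{S}_{N'}\to\mc{S}_N$.
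\end{thm}
\begin{proof}
Additional generators can be left fixed, so we may assume that $N=r^2n_0$ with $n_0=k(r+1)+2$. Take $m_0=lr$. Then $\mc{N}=M_r\otimes\mc{S}_N$ and, by Lemma \ref{isom}, $\mc{M}=M_r\otimes\mc{S}_{N'}$. Divide the indices $j$ into a pair $I_0$ and $k$ blocks of size $r+1$, and the indices $a$ into $l$ blocks of size $r$.

Apply Proposition \ref{step} to blocks $I$ and $J$. Let $\sigma$ be the automorphism of $\mc{M}$ which fixes $\mc{N}$ and is induced by $W_a\mapsto w_a^*W_a$ for $a\in J$, the other $W_a$ being fixed. Then $\alpha=\Phi\circ\sigma$ is admissible, with $\alpha(v_a)=U_ap$ for $a\in J$. Since $|w_a|_J=0$, property (ii) gives $|U_a|_J\leq L^{-1/2}$. By Lemma \ref{chain}, for $f\in\mc{L}$,
\begin{equation}\label{rec}
\begin{aligned}
|\alpha(f)|_I&\leq C\big(|f|_I+\sqrt L|f|_J\big),\\
|\alpha(f)|_J&\leq CL^{-1/2}\big(|f|_I+|f|_J\big),\\
|\alpha(f)|_0&\leq|f|_0+C\sqrt{\log L}\big(|f|_I+\sqrt L|f|_J\big).
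\end{aligned}
\end{equation}
By locality, the seminorms belonging to the other blocks are the same for $\alpha(f)$ as for $f$.

Let $K=3C\geq1$, with $C$ from (\ref{rec}), and let $R>K$. For $\nu\geq0$ put
$$\lambda_\nu=(KR)^{[\nu/k]},\qquad\epsilon_\nu=(K/R)^{[\nu/l]},\qquad L_\nu=\big\lceil(R\lambda_\nu/\epsilon_\nu)^2\big\rceil .$$
Let $\alpha_\nu$ be the automorphism just described, with $L=L_\nu$, with the block $I$ numbered $\nu$ mod $k$, and with the block $J$ numbered $\nu$ mod $l$. Put $\Theta_\nu=\alpha_{\nu-1}\circ\cdots\circ\alpha_0$.

Let $f\in\mc{L}$ have norm at most $1$ in $\mc{L}$, and let $f_\nu=\Theta_\nu(f)$. If $|f_\nu|_I\leq\lambda_\nu$ and $|f_\nu|_J\leq\epsilon_\nu$ for the blocks used at step $\nu$, then (\ref{rec}) gives $|f_{\nu+1}|_I\leq KR\lambda_\nu$ and $|f_{\nu+1}|_J\leq K\epsilon_\nu/R$. These are the bounds required when the same blocks are next used. By induction, for all blocks and all $\nu$,
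$$|f_\nu|_I\leq KR\lambda_\nu,\qquad|f_\nu|_J\leq\epsilon_\nu,\qquad|f_\nu|_0=O\big((\nu+1)^2\lambda_\nu\big),$$
the last because $\log L_\nu=O(\nu+1)$. By (\ref{poinc}), $\|f_\nu-Ef_\nu\|_2\leq l\epsilon_\nu$. Since $\alpha_\nu=\Phi$ on $\mc{N}$, property (iii) yields
$$\|f_{\nu+1}-f_\nu\|_2\leq2l\epsilon_\nu+CL_\nu^{-1/2}\lambda_\nu=O(\epsilon_\nu).$$
So $\Theta_\nu$ converges pointwise in $\|\cdot\|_2$ to an embedding $\theta:\mc{M}\to\mc{N}$ which fixes $M_r$. Moreover
$$\|\theta(f)-Ef_\nu\|_2=O(\epsilon_\nu),\qquad\|(1\otimes\Delta)^{1/2}Ef_\nu\|_2=O\big((\nu+1)^2\lambda_\nu\big).$$
Lemma \ref{crit} applies with $a=\frac1l\log\frac RK$ and any $b>\frac1k\log KR$. As $R\to\infty$, the resulting bound for $\frac a{a+b}$ tends to $\frac k{k+l}$. Hence $\theta(\mc{L})\subset M_r\otimes H^s(\mc{S}_N)$ if $R$ is large.

Next let $\Psi_\nu=\Theta_\nu^{-1}$, so that $\Psi_{\nu+1}=\Psi_\nu\circ\sigma^{-1}\circ\Phi^{-1}$, with $\sigma,\Phi$ from step $\nu$. By (i), $\|\Psi_{\nu+1}(X_j)-\Psi_\nu(X_j)\|\leq CL_\nu^{-1/2}\leq C\epsilon_\nu$. So $\Psi_\nu(X_j)$ has a limit $Y_j$, and
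$$\|\Theta_\nu(Y_j)-X_j\|=\|Y_j-\Psi_\nu(X_j)\|=O(\epsilon_\nu).$$
Thus $\theta(Y_j)=X_j$, and $\theta$ is onto.

It remains to estimate the regularity of $Y_j$. The automorphisms $\Psi_\nu\sigma^{-1}$ and $\Psi_{\nu+1}$ both send $v_a$ to $\Psi_\nu(w_a)\Psi_\nu(v_a)$, where $w_a=1$ if $a\notin J$. By induction and Lemma \ref{chain} they are admissible, with unitaries $U_a^{(\nu+1)}=\Psi_\nu(w_a)U_a^{(\nu)}$ and $U_a^{(0)}=W_a$. Put
$$\beta_\nu=\max_{D,j}\|D\Psi_\nu(X_j)\|_2,\qquad\gamma_\nu=\max_{D,a}\|DU_a^{(\nu)}\|_2 .$$
All these automorphisms fix the $X_j$ with $j\in I_0$. So (\ref{ch}), applied to $\Psi_\nu$ and $w_a$, and then to $\Psi_\nu\sigma^{-1}$ and $\Phi^{-1}(X_j)$, gives
\begin{align*}
\gamma_{\nu+1}&\leq\gamma_\nu+C\sqrt{L_\nu}\big(\beta_\nu+\sqrt{\log L_\nu}\big),\\
\beta_{\nu+1}&\leq C\big(\beta_\nu+L_\nu^{-1/2}\gamma_{\nu+1}+\sqrt{\log L_\nu}\big).
\end{align*}
Since $L_\nu$ is nondecreasing, $\beta'_\nu=\beta_\nu+L_\nu^{-1/2}\gamma_\nu$ satisfies $\beta'_{\nu+1}\leq C(\beta'_\nu+\sqrt{\log L_\nu})$. Hence $\beta_\nu=O(e^{b\nu})$ for some $b$ independent of $R$. By Lemma \ref{isom}(b) and Lemma \ref{crit}, again with $a=\frac1l\log\frac RK$, we get $Y_j\in M_r\otimes H^{s'}(\mc{S}_{N'})$ if $R$ is large. The generators of $\mc{S}_{N'}$ lie in $\mc{L}$, so the restriction of $\theta$ to the commutant of $M_r$ is $(s,s')$-regular.
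\end{proof}

\section{Sobolev regularity under compression}\label{amp}
We now pass from large numbers of generators to arbitrary ones. Compression by a projection of trace $\frac1q$ multiplies both $n-1$ and $m-1$ by $q^2$. The matrix units which it uses are not smooth, but we show that they cost an arbitrarily small part of the Sobolev exponent.

We use Voiculescu's description of the compression (\cite{Vo1}). Let $n,q\geq2$, let $p_1,\ldots,p_q$ be the spectral projections of $x_1$ for consecutive intervals of measure $\frac1q$, and let $\mc{D}$ be their span. Regard a triple $\varepsilon=(a,i,b)$, with $1\leq a,b\leq q$ and $2\leq i\leq n$, as an edge from $a$ to $b$, with opposite edge $(b,i,a)$, and put $x_\varepsilon=p_ax_ip_b$. Call the edges $(1,2,b)$ with $b\geq2$, and their opposites, \emph{special}. The other edges are \emph{ordinary}, and their number is
$$N_n=(n-1)q^2-2(q-1).$$
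Let $\mc{B}$ be generated by $x_1$ and the special $x_\varepsilon$. It does not depend on $n$. The polar parts $e_{1b}$ of the elements $p_1x_2p_b$, $b\geq2$, determine matrix units $e_{ab}\in\mc{B}$ with $e_{aa}=p_a$.

The ordinary $x_\varepsilon$ form a $\mc{D}$-valued semicircular family, free from $\mc{B}$ over $\mc{D}$. The elements $z_\varepsilon=\sqrt q\,e_{1a}x_\varepsilon e_{b1}$ therefore form a $p_1\mc{B}p_1$-valued semicircular family with scalar covariance. In other words, their normalized real and imaginary parts are a semicircular system with $N_n$ elements, free from $p_1\mc{B}p_1$, and
\begin{equation}\label{compr}
\mc{S}_n=M_q\otimes\big(p_1\mc{B}p_1*\mc{S}_{N_n}\big).
\end{equation}

\begin{prop}\label{transfer}
If $0<s<s_1<1$, then $M_q\otimes H^{s_1}(\mc{S}_{N_n})\subset H^s(\mc{S}_n)$, and every $x_\varepsilon$ belongs to $H^s(\mc{S}_n)$.
\end{prop}
\begin{proof}
Fix $\gamma<1$ with $\gamma^2s_1\geq s$. Since $P_k(2\cos t)=\sin((k+1)t)/\sin t$, the Chebyshev coefficients of a step function are $O(1/k)$. So step functions of a semicircular element lie in $H^\gamma$.

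Let $\mc{A}=W^*(x_1)$. Grouping the consecutive letters $1$ in a tensor gives
$$L^2(\mc{S}_n)=\bigoplus_{k\geq0}L^2(\mc{A})\otimes\big(\mb{C}^{n-1}\otimes L^2(\mc{A})\big)^{\otimes k}.$$
On the $k$-th summand, $\Delta=k+\Delta_0+\cdots+\Delta_k$, where $\Delta_i$ is the number operator of the $i$-th copy of $L^2(\mc{A})$. These operators commute, so $(1+\Delta)^\gamma\leq1+k+\sum_i\Delta_i^\gamma$. Let $\mc{M}_0=W^*(\mc{D},x_2,\ldots,x_n)$. The subspace $L^2(\mc{M}_0)$ is obtained by replacing each $L^2(\mc{A})$ with the finite dimensional space $\mc{D}\subset H^\gamma$. If $\Delta'$ is multiplication by $k$ on the $k$-th summand, it follows that
\begin{equation}\label{t1}
\|(1+\Delta)^{\gamma/2}\xi\|_2\leq C_{q,\gamma}\|(1+\Delta')^{1/2}\xi\|_2\qquad(\xi\in L^2(\mc{M}_0)).
\end{equation}
In particular $x_\varepsilon\in H^\gamma$.

The space $L^2(\mc{M}_0)$ has an orthonormal basis indexed by the paths of edges, and $\Delta'$ is the length of paths. The operator $\sqrt q\,x_\varepsilon$ is the sum of the creation of $\varepsilon$ and the annihilation of the opposite edge. Let $\mc{B}_0$ be generated by $\mc{D}$ and the special $x_\varepsilon$. Grouping consecutive special edges, we write $L^2(\mc{M}_0)$ as the direct sum, over all finite sequences of ordinary edges $(a_1,i_1,b_1),\ldots,(a_d,i_d,b_d)$, of the spaces
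$$L^2(\mc{B}_0)p_{a_1}\otimes p_{b_1}L^2(\mc{B}_0)p_{a_2}\otimes\cdots\otimes p_{b_d}L^2(\mc{B}_0).$$
On such a summand, $\Delta'$ is $d$ plus the sum of the length operators of the $d+1$ factors. The subspace $M_q\otimes L^2(\mc{S}_{N_n})$ is obtained by replacing each $L^2(\mc{B}_0)$ with the span of the $e_{ab}$, and its number operator $\Delta''$ is multiplication by $d$.

Each $e_{ab}$ is in the domain of $(\Delta')^{\gamma/2}$. Indeed, let $c=\sqrt q\,p_1x_2p_b$. Then $c+c^*$ is semicircular in its corner, $e_{1b}=p_1\mathrm{sign}(c+c^*)p_b$, and $p_1P_k(c+c^*)p_b$ is a multiple of a path of length $k$. For distinct $a,b\geq2$, the expansion of $e_{ab}=e_{a1}e_{1b}$ is, up to a constant, the concatenation of two such expansions. The argument used for (\ref{t1}) now gives
\begin{equation}\label{t2}
\|(1+\Delta')^{\gamma/2}\xi\|_2\leq C_{q,\gamma}\|(1+\Delta'')^{1/2}\xi\|_2\qquad(\xi\in M_q\otimes L^2(\mc{S}_{N_n})).
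\end{equation}
By interpolation (the Heinz inequality), (\ref{t1}) and (\ref{t2}) remain true when both exponents are multiplied by the same number in $[0,1]$. Using $s_1$ in (\ref{t2}) and $\gamma s_1$ in (\ref{t1}), we obtain $M_q\otimes H^{s_1}(\mc{S}_{N_n})\subset H^{\gamma^2s_1}(\mc{S}_n)$.
\end{proof}

\subsection{The critical exponent of free group factors}
\begin{thm}\label{main}
Let $2\leq n<m<\infty$ and $s>0$. The following are equivalent:
\begin{enumerate}
\item $s<\frac{n-1}{m-1}$;
\item for every $s'<1$ there is an $(s,s')$-regular isomorphism $\mc{S}_m\to\mc{S}_n$;
\item $\mc{S}_n$ is generated by a semicircular system $y_1,\ldots,y_m\in H^s$;
\item $\mc{S}_n$ is generated by self-adjoint elements $y_1,\ldots,y_m\in H^s$ with $\chi(y_1,\ldots,y_m)>-\infty$.
\end{enumerate}
\end{thm}
\begin{proof}
The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) are clear, and (4)$\Rightarrow$(1) is Theorem \ref{obstruction}.

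Assume (1). Let $r\geq2$, let $q$ be a large multiple of $r(r^2-1)$, and define $l$ by
$$N_m-N_n=(m-n)q^2=lr(r^2-1).$$
Let $k$ be the largest integer with $r^2(k(r+1)+2)\leq N_n$. Then
$$\lim_{q\to\infty}\frac kl=\frac{r-1}{r}\cdot\frac{n-1}{m-n}.$$
So we can choose $r$, and then $q$, such that $\frac k{k+l}>s$. Take $s<s_1<\frac k{k+l}$ and $s'<s_1'<1$. Theorem \ref{large} provides an $(s_1,s_1')$-regular isomorphism $\theta_0:\mc{S}_{N_m}\to\mc{S}_{N_n}$. By (\ref{compr}), $\theta=\mathrm{id}\otimes(\mathrm{id}*\theta_0)$ is an isomorphism $\mc{S}_m\to\mc{S}_n$ which is the identity on $\mc{B}$.

In particular $\theta(x_1)=x_1$. Each $x_i$ with $i\geq2$ is a sum of elements $x_\varepsilon$. The special ones are fixed by $\theta$, and the ordinary ones are sent to $q^{-1/2}e_{a1}\theta_0(z_\varepsilon)e_{1b}\in M_q\otimes H^{s_1}(\mc{S}_{N_n})$. By Proposition \ref{transfer}, $\theta(x_i)\in H^s(\mc{S}_n)$. The same argument applies to $\theta^{-1}$, with $s'$ and $s_1'$.
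\end{proof}

\begin{cor}\label{rate}
Let $2\leq n<m<\infty$. If $\alpha<\frac{n-1}{2(m-1)}$, then $\mc{S}_n$ is generated by a semicircular system $y_1,\ldots,y_m$ with $E_d(y_i)=O(d^{-\alpha})$. If $\alpha>\frac{n-1}{2(m-1)}$, then no system of $m$ generators with finite free entropy has this property.
\end{cor}
\begin{proof}
Combine Theorem \ref{main} with Lemma \ref{crit}.
\end{proof}

Lowering the number of generators is possible at every exponent below $1$.

\begin{cor}\label{down}
If $2\leq n<m<\infty$ and $s'<1$, then $\mc{S}_m$ is generated by a semicircular system with $n$ elements lying in $H^{s'}(\mc{S}_m)$.
\end{cor}
\begin{proof}
Take $\theta^{-1}(x_1),\ldots,\theta^{-1}(x_n)$, with $\theta$ as in Theorem \ref{main}(2).
\end{proof}

\begin{rem}
Theorem \ref{main} includes the endpoint, but we do not know whether Corollary \ref{down} holds for $s'=1$. Also, our Sobolev spaces are those of semicircular generators. We have not proved the analogous existence statement for the spaces defined by the word length of $\mb{F}_n$.
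\end{rem}

\end{document}
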